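\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ee}{\varepsilon}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title[Cross covariogram and recognition of convexity]{The cross covariogram and the recognition\\ of convexity in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
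The cross covariogram $g_{H,K}$ of two sets records the measure of the intersection of $H$ with each translate of $K$, and $g_K=g_{K,K}$ is the covariogram of $K$. We settle two uniqueness problems for these functions in the plane, without any regularity assumption.

First, $g_{H,K}$ determines every pair of planar convex bodies, up to the obvious ambiguities and with the sole exception of two known families of pairs of parallelograms. This was known for polygons and for bodies of class $C^8_+$.

Second, every planar convex body is determined by its covariogram, up to translations and reflections, among all measurable sets. This follows from a sharp inequality which shows how to read convexity in the covariogram. We also prove that in $\R^3$ a measurable set with the covariogram of a $C^2_+$ convex body is convex.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ and $K$ be subsets of $\R^n$ of finite Lebesgue measure $\la_n$. Their \emph{cross covariogram} is
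\[
g_{H,K}(x)=\la_n\big(H\cap(K+x)\big)=(1_H\ast 1_{-K})(x),\qquad x\in\R^n,
\]
and $g_K=g_{K,K}$ is the \emph{covariogram} of $K$. To know $g_K$ is to know the modulus of the Fourier transform of $1_K$. For this reason the function occurs in phase retrieval and in diffraction, as well as in stochastic geometry; see the survey \cite{B23}.

Matheron \cite{M86} asked whether $g_K$ determines a convex body $K$ among convex bodies, up to translations and reflections (by \emph{reflection} we mean reflection in a point, unless we say otherwise). The answer is yes for $n=2$, by Averkov and Bianchi \cite{AB09}, and no for $n\geq4$, by Bianchi \cite{B05}. A recent preprint of Liu, Lu, Sun and Yang \cite{LLSY} gives a positive answer for $n=3$, and Bianchi \cite{B16} gives one in every dimension within a class of smooth bodies.

In these results there is one unknown set, and it is known beforehand to be convex. This paper treats the two problems that arise when either restriction is dropped.

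The first problem has two unknown bodies. The pairs $(H,K)$ and $(H',K')$ are \emph{trivial associates} if $(H',K')$ equals $(H+x,K+x)$ or $(-K+x,-H+x)$ for some $x$. Such pairs have the same cross covariogram.

\smallskip
\textbf{Cross covariogram Problem.} \emph{If two pairs of convex bodies have the same cross covariogram, must they be trivial associates?}
\smallskip

There are exceptions in the plane. Let $e_1,e_2$ be the standard basis and let $[v]$ be the segment with endpoints $\pm v$. For $a,b,c,d>0$, $s\in\R$ and $y\in\R^2$ consider the parallelograms
\begin{equation}\label{ex1}
\begin{aligned}
H&=[ae_1]+[b(e_1+e_2)], & K&=[ce_2]+[d(e_2-e_1)]+y,\\
H'&=[ae_1]+[d(e_2-e_1)], & K'&=[ce_2]+[b(e_1+e_2)]+y,
\end{aligned}
\end{equation}
and
\begin{equation}\label{ex2}
\begin{aligned}
H&=[ae_1]+[be_2], & K&=[ce_1]+[d(se_1+e_2)]+y,\\
H'&=[ce_1]+[be_2], & K'&=[ae_1]+[d(se_1+e_2)]+y.
\end{aligned}
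\end{equation}
In both cases $g_{H,K}=g_{H',K'}$. Bianchi \cite{B09} presents these examples, the first of which was found with R.~J.~Gardner. He proves that there are no others among polygons, and asks what happens for other planar bodies. In \cite[Section~6]{B16} he proves uniqueness when the four bodies are planar and of class $C^8_+$, by studying the complex zeros of their Fourier transforms. We solve the planar problem completely.

\begin{theorem}\label{teo_cross}
Let $H$, $K$, $H'$ and $K'$ be planar convex bodies. Then $g_{H,K}=g_{H',K'}$ if and only if one of the following holds:
\begin{enumerate}[(I)]
\item $(H,K)$ and $(H',K')$ are trivial associates;
\item after an affine transformation of the plane, the two pairs are, in some order, trivial associates of the two pairs in \eqref{ex1} or of the two pairs in \eqref{ex2}.
\end{enumerate}
\end{theorem}

The theorem of Averkov and Bianchi is the case $H=K$, $H'=K'$. We do not use it in the proof of Theorem~\ref{teo_cross}.

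The second problem concerns the assumption of convexity.

\smallskip
\textbf{Convexity Problem.} \emph{If a set has the covariogram of a convex body, must it be convex?}
\smallskip

Benassi, Bianchi and D'Ercole \cite{BBD} give a positive answer for two classes of planar compact sets. One consists of the sets which are the closure of their interior and whose interior has at most two components. The other consists of the sets bounded by finitely many disjoint simple closed polygonal curves. We remove every hypothesis.

\begin{theorem}\label{teo_measurable}
Let $K$ be a planar convex body and let $E\subset\R^2$ be a measurable set with $g_E=g_K$. Then, up to a null set, $E$ is a translate of $K$ or of $-K$.
\end{theorem}

The same holds among all integrable densities $\rho$ with $0\leq\rho\leq1$. Indeed $|\widehat\rho\,|=|\widehat{1_K}|$ implies $\int\rho=\int\rho^2$, so that $\rho$ is a characteristic function. In space we can treat smooth bodies.

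\begin{theorem}\label{teo_space}
Let $K\subset\R^3$ be a convex body of class $C^2_+$ and let $E\subset\R^3$ be a measurable set with $g_E=g_K$. Then, up to a null set, $E$ is a convex body.
\end{theorem}

Together with \cite{LLSY}, this shows that $E$ is a translate of $K$ or of $-K$. We do not settle the Convexity Problem for general bodies when $n\geq3$, nor the Cross covariogram Problem when $n\geq3$.

Let us describe the proof of Theorem~\ref{teo_cross}. Write the cross covariogram as $f=1_{K_1}\ast1_{K_2}=1_{L_1}\ast1_{L_2}$. Near a suitable boundary point of $\supp f$, an interior point $x$ is in exactly two ways the sum of a point of $\pa K_1$ and a point of $\pa K_2$. The four points involved bound two equal chords, and $\nabla f(x)$ gives their common vector. At each end of the chords we record by a sign which of the two boundaries is steeper. The function $f$ determines the two signs up to a common factor $\pm1$. For the covariogram, the formula for the gradient goes back to Matheron \cite{M86}, and the use of $1+\det D^2f$ to detect the order of the tangents comes from Averkov and Bianchi \cite{AB07,AB09}.

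The main difficulty is that the factor might change from place to place. In \cite{B16} an ambiguity of this kind is removed by analytic continuation, which is not available here. We show instead that the set where both signs vanish cannot separate the chords under consideration. Once the factor is constant, an iteration on chords proves that the two pairs agree locally. The theorem of supports then shows that local agreement is global, unless all four bodies are polygons. For polygons we appeal to \cite{B09}.

Theorem~\ref{teo_measurable} rests on a count. The covariogram determines the integral, over all translations, of the number of points in which $\pa E$ crosses its translate. At least two crossings occur almost everywhere in $\{\nabla g_E\neq0\}$. When $g_E=g_K$ these account for the whole integral.

\section{Notation and preliminaries}

\subsection{Basic notation}
We write $o$ for the origin, $\scal{x}{y}$ for the scalar product, $B(x,r)$ for the closed ball and $\cH^k$ for the $k$-dimensional Hausdorff measure. In the plane, $\cR$ is the counterclockwise rotation by $\pi/2$. The circle $S^1$ and the boundaries of planar convex bodies are oriented counterclockwise, and $(u_0,u_1)$ is the open arc of $S^1$ from $u_0$ to $u_1$.

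\subsection{Convex bodies and convolutions}
Our reference for convexity is \cite{Sc}. A \emph{convex body} is a compact convex set with interior points. It is of class $C^k_+$ if its boundary is $C^k$ with positive Gauss curvature. For a compact convex set $K$ we denote by $h_K$ its support function, by $w_K(u)=h_K(u)+h_K(-u)$ its width, by $F(K,u)$ its face with outer normal $u$, and by $S_K$ its surface area measure. We put $DK=K+(-K)$.

For a planar convex body $K$ and $y\in\pa K$, the set $N(K,y)$ of outer unit normals at $y$ is a closed arc shorter than $\pi$. It is upper semicontinuous in $y$.

In the plane $S_K=h_K''+h_K$ in the sense of distributions on $S^1$. Thus $S_{K+L}=S_K+S_L$, and $S_K=S_L$ on an open arc if and only if $h_K-h_L$ agrees there with a linear function. A body is a polygon if and only if $\supp S_K$ is finite. For a segment, $\supp S_K$ has at most two points.

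If $y\in K$ and $z\in L$, then $y+z\in F(K+L,u)$ if and only if $y\in F(K,u)$ and $z\in F(L,u)$. Hence, for $y\in\pa K$ and $z\in\pa L$,
\begin{equation}\label{common_normal}
y+z\in\pa(K+L)\quad\Longleftrightarrow\quad N(K,y)\cap N(L,z)\neq\emptyset.
\end{equation}
An extreme point of $K+L$ has only one decomposition $y+z$ with $y\in K$, $z\in L$.

The Titchmarsh--Lions theorem of supports \cite[Theorem~4.3.3]{Ho} states that, for nonzero compactly supported distributions $\phi$ and $\psi$,
\begin{equation}\label{titchmarsh}
\conv\supp(\phi\ast\psi)=\conv\supp\phi+\conv\supp\psi.
\end{equation}
For a convex body $K\subset\R^n$ we have $\supp g_K=DK$. By the Brunn--Minkowski inequality, $g_K^{1/n}$ is concave on $DK$.

\subsection{Sets of finite perimeter}
We refer to \cite{AFP}. If $E$ has finite perimeter, $\pa^*E$ is its reduced boundary and $S_E$ is the image under the outer normal of the restriction of $\cH^{n-1}$ to $\pa^*E$.

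Galerne \cite{Ga} proves that a set $E$ of finite measure has finite perimeter if and only if $g_E$ is Lipschitz, and that in this case
\begin{equation}\label{galerne}
\lim_{t\to0^+}\frac{g_E(o)-g_E(tv)}{t}=\frac12\int_{S^{n-1}}|\scal{u}{v}|\,dS_E(u),\qquad v\in S^{n-1}.
\end{equation}
The right-hand side is the support function of the \emph{projection body} $\Pi E$. The cosine transform is injective on even measures. Therefore, if $g_E=g_K$ for a convex body $K$, then $E$ has finite perimeter, $\Pi E=\Pi K$, and $S_E$ and $S_K$ have the same even part.

In the plane, the formula for the area of a zonoid gives
\begin{equation}\label{zonoid}
\la_2(\Pi E)=\frac12\int_{S^1}\int_{S^1}|\det(u,v)|\,dS_E(u)\,dS_E(v),
\end{equation}
and $\Pi K=\cR(DK)$ when $K$ is convex.

\section{Some information contained in the cross covariogram near the boundary of its support}

In this section $P_1$ and $P_2$ are planar convex bodies, $M=P_1+P_2$ and $f=1_{P_1}\ast1_{P_2}$. Thus $f(x)$ is the area of
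\[
Q(x)=P_1\cap(x-P_2).
\]
A \emph{representation} of $x$ is a pair $(y,z)\in\pa P_1\times\pa P_2$ with $y+z=x$.

When $N(P_1,y)\cup N(P_2,z)$ lies in an open half-circle we define the \emph{sign} $\sg(y,z)$ as follows. It is $0$ if the two arcs meet. Otherwise it is the sign of $\det(\nu_2,\nu_1)$, for any $\nu_1\in N(P_1,y)$ and $\nu_2\in N(P_2,z)$. Suppose that, near $y$ and $z$, the bodies are epigraphs of convex functions, with supporting lines of slopes $a$ and $b$ at these points. Then a nonzero sign equals $\sign(a-b)$.

A point $m\in\pa M$ is \emph{tame} for $(P_1,P_2)$ if it has only one decomposition $m=m_1+m_2$ with $m_i\in P_i$, and $N(P_1,m_1)\cup N(P_2,m_2)$ lies in an open half-circle.

\begin{lemma}\label{lem_chords}
Let $m$ be tame. For every sufficiently small open disc $W$ centred at $m$ the following assertions hold in $\Omega=W\cap\inte M$.
\begin{enumerate}[(I)]
\item\label{I} Each $x\in\Omega$ has exactly two representations: $(y,z')$, of sign $-1$, and $(y',z)$, of sign $+1$. They depend continuously on $x$.
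\item\label{II} The vector $d=y'-y=z'-z$ satisfies $\nabla f=\cR d$.
\item\label{III} The signs $\alpha=\sg(y,z)$ and $\beta=\sg(y',z')$ are defined, and each is constant near any point where it is not zero. Moreover $\alpha(x)=0$ if and only if $x-d\in\pa M$, and $\beta(x)=0$ if and only if $x+d\in\pa M$.
\item\label{IV} Almost everywhere in $\Omega$, $\nabla f$ is differentiable and
\[
\sign(1+\det D^2f)=-\alpha\beta.
\]
\item\label{V} Suppose that $W$ contains the midpoint $c$ of an edge $F(M,u)$, and let $\ell_i=S_{P_i}(\{u\})$. If $x\in\Omega$ tends to $c$ along a segment, then $|d|\to\min\{\ell_1,\ell_2\}$. If $\ell_1\neq\ell_2$, then eventually $\alpha=\sign(\ell_1-\ell_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rotate the plane so that the half-circle in the definition of tameness is the lower one. Near $m_i$ the body $P_i$ is then the epigraph of a Lipschitz convex function $p_i$, defined in an open interval. By compactness, $Q(x)$ tends to $\{m_1\}$ as $x\in M$ tends to $m$. For $x=(X,Y)\in M$ near $m$ we have
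\[
Q(x)=\{(t,s):p_1(t)\leq s\leq Y-p_2(X-t)\}.
\]
Indeed the two convex sets agree in a fixed open disc centred at $m_1$, and the first is a nonempty compact subset of that disc.

\emph{Assertion \eqref{I}.} Let $\phi_X(t)=p_1(t)+p_2(X-t)$. If $x\in\Omega$, then $Q(x)$ has interior points. Hence $\{\phi_X\leq Y\}$ is an interval $[t_-,t_+]$, with $\phi_X=Y$ at its endpoints and $\phi_X<Y$ inside. Let $y$, $y'$ be the points of the graph of $p_1$ over $t_-$, $t_+$, and let $z$, $z'$ be the points of the graph of $p_2$ over $X-t_+$, $X-t_-$. The representations of $x$ are $(y,z')$ and $(y',z)$.

Let $a,a',b,b'$ be the slopes of arbitrary supporting lines at $y,y',z,z'$. Since $a-b'$ and $a'-b$ are subgradients of $\phi_X$ at $t_-$ and $t_+$,
\begin{equation}\label{slopes}
a<b'\qquad\text{and}\qquad b<a'.
\end{equation}
This gives the signs. It also shows that $t_-$ and $t_+$ are locally Lipschitz functions of $x$.

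\emph{Assertion \eqref{II}.} Differentiating $f(x)=\int\max\{Y-\phi_X(t),0\}\,dt$ we get
\[
\pa_Xf=p_2(X-t_+)-p_2(X-t_-),\qquad \pa_Yf=t_+-t_-.
\]

\emph{Assertion \eqref{III}.} The first part follows from the upper semicontinuity of the sets of normals. The second follows from \eqref{common_normal}, since $y+z=x-d$ and $y'+z'=x+d$.

\emph{Assertion \eqref{IV}.} If one of $y,y',z,z'$ is a corner, then $x$ lies on one of countably many translates of $\pa P_1$ or $\pa P_2$. Outside this null set we may differentiate the equations $\phi_X(t_\pm)=Y$, and we obtain
\[
\nabla t_-=\frac{(-b',1)}{a-b'},\qquad \nabla t_+=\frac{(-b,1)}{a'-b}.
\]
The differential of $d$ is $(1,a')\otimes\nabla t_+-(1,a)\otimes\nabla t_-$. Therefore
\[
1+\det D^2f=1-\frac{(a'-a)(b'-b)}{(a'-b)(b'-a)}=-\frac{(a-b)(a'-b')}{(a'-b)(b'-a)},
\]
and the denominator is positive by \eqref{slopes}.

\emph{Assertion \eqref{V}.} The set $Q(c)$ is the segment of length $\min\{\ell_1,\ell_2\}$ contained in $F(P_1,u)$ and concentric with it. The map $Q$ is upper semicontinuous, and for $x_0\in M$ and $0<t<1$,
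\[
Q((1-t)c+tx_0)\supset(1-t)Q(c)+tQ(x_0).
\]
So $Q(x)\to Q(c)$ along segments. The points $y$ and $y'$ are the leftmost and rightmost points of $Q(x)$, and hence they tend to the endpoints of $Q(c)$.

If $\ell_1>\ell_2$, they eventually lie in the relative interior of $F(P_1,u)$. Then $a=a'>b$, so $\alpha=1$. The case $\ell_1<\ell_2$ is symmetric.
\end{proof}

For polygons, the determination of $\min\{\ell_1,\ell_2\}$ at the midpoint of an edge is in \cite{B09}. The next lemma says that few translates of $P_2$ are tangent to $P_1$ in two directions.

\begin{lemma}\label{lem_double}
Let $\cN$ be the set of points which belong to $F(P_1,u)-F(P_2,u)$ for two linearly independent vectors $u\in S^1$. Then $\cH^1(\cN)=0$. In particular, a connected subset of $\cN$ has at most one point.
\end{lemma}

\begin{proof}
Parametrize $\pa M$ by arc length as $y(s)+z(s)$, with $y(s)\in\pa P_1$ and $z(s)\in\pa P_2$ both moving counterclockwise. Along an edge of $M$ we let $y$ move first and $z$ afterwards. Since $S_M=S_{P_1}+S_{P_2}$, the maps $y$ and $z$ are Lipschitz. Put $c_0=y-z$. Let $u_1,u_2,\dots$ be the atoms of $S_M$, and let $c_j$ be an affine parametrization of the segment $F(P_1,u_j)-F(P_2,u_j)$.

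Say that $u$ is \emph{attached} to $(j,s)$ if $j=0$ and $u\in N(M,y(s)+z(s))$, or if $j\geq1$ and $u=u_j$. Each point of $F(P_1,u)-F(P_2,u)$ equals $c_j(s)$ for some $(j,s)$ to which $u$ is attached. For almost every $s$ the derivative $c_j'(s)$ exists and is orthogonal to every attached $u$. For $j=0$ this holds because $\scal{y(\cdot)}{u}$ and $\scal{z(\cdot)}{u}$ are maximal at $s$.

By the area formula, the parameters where this fails, and those where $c_j'(s)=0$, have an $\cH^1$-null image. A point of $\cN$ outside these images equals $c_j(s)=c_k(s')$, with $c_j'(s)$ and $c_k'(s')$ linearly independent. Then $(s,s')$ is an isolated solution of this equation, and there are only countably many such solutions.
\end{proof}

\section{Local determination of a pair of planar convex bodies}

In this section and in the next one $K_1$, $K_2$, $L_1$ and $L_2$ are planar convex bodies with
\begin{equation}\label{equation}
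f=1_{K_1}\ast1_{K_2}=1_{L_1}\ast1_{L_2}.
\end{equation}
Then $M=K_1+K_2=L_1+L_2$, and we define the signed measures
\[
\sigma_1=S_{K_1}-S_{L_1}=S_{L_2}-S_{K_2},\qquad \sigma_2=S_{K_1}-S_{L_2}=S_{L_1}-S_{K_2}.
\]
Exchanging the two pairs, or the two bodies in a pair, at most permutes $\sigma_1$ and $\sigma_2$ and changes their signs.

\begin{proposition}\label{prop_local}
For each $u_0\in S^1$ there is an arc $(u_0,u_1)$ on which $\sigma_1$ or $\sigma_2$ vanishes.
\end{proposition}

Fix $u_0$, and call a body $P$ \emph{cornered} if $S_P$ vanishes on some arc $(u_0,u_1)$. Equivalently, at the last point of $F(P,u_0)$ the arc of normals extends past $u_0$. If some $K_i$ and some $L_j$ are cornered, the proposition is obvious. If both bodies of a pair are cornered, then so is $M$, and so are all four bodies. We may therefore assume that
\begin{equation}\label{not_cornered}
\text{$K_1$, $L_1$ and $L_2$ are not cornered.}
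\end{equation}

Let $m_0$ be the last point of $F(M,u_0)$. It is an extreme point of $M$. It is tame for $(L_1,L_2)$, because the two arcs of normals involved are shorter than $\pi$ and end at $u_0$.

For a short arc $J=(u_0,u_1)$, let $\Gamma_J$ be the open arc of $\pa M$ from $m_0$ to the first point of $F(M,u_1)$. It consists of the points $m\in\pa M$ with $N(M,m)\subset J$. It is nonempty, and it shrinks to $m_0$ as $J$ shrinks.

Where Lemma~\ref{lem_chords} applies to both pairs, we distinguish the signs by the subscripts $K$ and $L$. By Assertion~\eqref{II} the vector $d$ is the same for the two pairs. By Assertion~\eqref{III}, $\alpha_K$ and $\alpha_L$ have the same zeros, and so do $\beta_K$ and $\beta_L$. By Assertion~\eqref{IV}, $\alpha_K\beta_K=\alpha_L\beta_L$ almost everywhere. This identity then holds everywhere, since both sides are locally constant where they are not zero. Hence
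\begin{equation}\label{factor}
(\alpha_L,\beta_L)(x)=\ee(x)\,(\alpha_K,\beta_K)(x),\qquad \ee(x)\in\{-1,1\}.
\end{equation}
The factor $\ee(x)$ is uniquely determined and locally constant on the open set where $(\alpha_K,\beta_K)\neq(0,0)$.

\begin{lemma}\label{lem_signs}
Assume \eqref{not_cornered}. There are an arc $J=(u_0,u_1)$ and an open set $O\supset\Gamma_J$ with the following properties. For each of the two pairs, $O$ is covered by discs as in Lemma~\ref{lem_chords}. In $O\cap\inte M$, formula \eqref{factor} holds with a constant $\ee$.
\end{lemma}

\begin{proof}
\emph{Case 1: $K_2$ is cornered.} Take $J$ so short that $\Gamma_J$ lies in the disc given by Lemma~\ref{lem_chords} for $(L_1,L_2)$ at $m_0$, and that $J\subset N(K_2,k)$ for some $k\in\pa K_2$. A point $m\in\Gamma_J$ has the unique decomposition $(m-k)+k$, and $N(K_1,m-k)=N(M,m)\subset J$. Thus $m$ is tame for $(K_1,K_2)$.

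For $x\in\inte M$ near $m$, all normals of $K_1$ along the arc from $y$ to $y'$ lie in $J$. So does the normal of the chord $d$. It follows that $z$ strictly precedes $k$ and $z'$ strictly follows $k$, and hence that $(\alpha_K,\beta_K)=(1,-1)$. Let $O$ be a union of small discs, one centred at each point of $\Gamma_J$. Then $O\cap\inte M$ is connected and $\ee$ is locally constant on it.

\emph{Case 2: $K_2$ is not cornered.} Now $m_0$ is tame for both pairs. Let $W$ be a disc centred at $m_0$ which serves for both, and let $\Omega=W\cap\inte M$.

\emph{Step 1: a parametrization by chords of $K_1$.} Use the coordinates and the functions $p_1$, $p_2$ of the proof of Lemma~\ref{lem_chords} for $(K_1,K_2)$. After translations we may suppose that both summands of $m_0$ have abscissa $0$. Let $s_0$ be the slope corresponding to $u_0$. The slopes of $p_i$ are at most $s_0$ to the left of $0$. To the right of $0$ they exceed $s_0$, and they tend to $s_0$ at $0$.

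Fix a small $\eta>0$. Choose $\delta\in(0,\eta)$ so that the slopes of $p_1$ on $(0,\delta)$ are smaller than those of $p_2$ at $\eta$. Let $\gamma$ be the graph of $p_1$ over $(0,\delta)$, ordered from left to right, and let
\[
T=\{(y,y')\in\gamma\times\gamma:y<y'\}.
\]
For $(y,y')\in T$, let $Z(y,y')$ be the set of points $z$ on the graph of $p_2$ such that $z'=z+y'-y$ is also on that graph.

The difference quotients of $p_2$ with a fixed step are continuous and nondecreasing. Therefore $Z(y,y')$ is a nonempty compact arc, possibly a point, lying over $(-\eta,\eta)$. It is upper semicontinuous in $(y,y')$. If $\eta$ is small, all the points $y+z'$ belong to $W$.

Let $D$ be the set of $(y,y')\in T$ such that $\sg(y,z)=\sg(y',z')=0$ for some $z\in Z(y,y')$. Let $D_0$ be the set of $(y,y')\in T$ such that, for some $z\in Z(y,y')$, the arc from $z$ to $z'$ is a translate of the arc from $y$ to $y'$. Both sets are closed in $T$, and $D_0\subset D$. Put $T_0=T\setminus D_0$. We record two facts.
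\begin{enumerate}[(a)]
\item If $(y,y')\in T_0$ and $z\in Z(y,y')$, then $x=y+z'$ lies in $\Omega$, and $y,y',z,z'$ are the points associated with $x$ in Lemma~\ref{lem_chords}. Indeed, if $x=y+z'=y'+z$ were in $\pa M$, the four points would have a common normal, and the two arcs would be equal segments.
\item Suppose that $Z(y,y')$ has more than one point. Then all the chords $[z,z']$ lie in an edge of $K_2$, and each has an endpoint in the relative interior of that edge. If the arc from $y$ to $y'$ is a segment, then $(y,y')\in D_0$. If it is not, the normal of the edge is a normal of $K_1$ neither at $y$ nor at $y'$, and $(y,y')\notin D$.
\end{enumerate}

Let $(y,y')\in T\setminus D$. By (a), the number $\ee(y+z')$ is uniquely determined for each $z\in Z(y,y')$. It does not depend on $z$, because $Z(y,y')$ is connected. By upper semicontinuity this defines a locally constant function on $T\setminus D$.

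\emph{Step 2: $T\setminus D$ is connected.} We may suppose that this set is not empty. The open set $T_0$ has the property
\begin{equation}\label{upper_set}
(y,y')\in T_0,\quad \tilde y\leq y,\quad \tilde y'\geq y'\quad\Longrightarrow\quad(\tilde y,\tilde y')\in T_0.
\end{equation}
Identify $\gamma$ with $(0,\delta)$. By \eqref{upper_set}, homotheties centred at the corner with coordinates $0$ and $\delta$ deform any compact subset of $T_0$, within $T_0$, into a rectangle contained in $T_0$. Thus $T_0$ is a simply connected domain, and is homeomorphic to $\R^2$.

If a closed subset of $\R^2$ separates two points, then one of its components separates them \cite[Chapter~V, Theorem~14.3]{Ne}. So it suffices to show that no component $\Lambda$ of $D\cap T_0$ disconnects $T_0$.

On $D\cap T_0$ the set $Z(y,y')$ is a single point $z$, by (b). Hence $e=y-z=y'-z'$ is a continuous function there. Let $u$ be a common normal at $y$ and $z$, and let $u'$ be a common normal at $y'$ and $z'$. We have $u\neq u'$, since $\sg(y,z')\neq0$ by (a). Both vectors lie in the lower half-circle, so they are independent, and $e\in\cN$. By Lemma~\ref{lem_double}, $e$ is constant on $\Lambda$.

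For this value of $e$ let
\[
C_e=\{y\in\gamma: y-e\in\pa K_2,\ N(K_1,y)\cap N(K_2,y-e)\neq\emptyset\}.
\]
This set is closed in $\gamma$, and $C_e-e$ lies on the graph of $p_2$ by the choice of $\delta$. We have $\Lambda\subset I\times I'$ for two components $I$ and $I'$ of $C_e$. They are distinct, since otherwise $\Lambda\subset D_0$. Thus $I$ lies to the left of $I'$, and $I\times I'\subset D$.

No pair $(y,y')\in I\times I'$ belongs to $D_0$. Otherwise the arc from $y$ to $y'$, translated by $-e$, would lie in $\pa K_2$. This is clear if $Z(y,y')$ is a point, and follows from (b) if it is not. The whole arc would then lie in $C_e$, contrary to $I\neq I'$. We conclude that $\Lambda=I\times I'$.

In particular $(\max I,\min I')\in T_0$. Choose $(y_1,y_1')\in T_0$ with $y_1>\max I$ and $y_1'<\min I'$. By \eqref{upper_set}, the open rectangle $R=\{(y,y')\in T:y<y_1,\ y'>y_1'\}$ satisfies $\Lambda\subset R\subset T_0$. The set $R\setminus\Lambda$ is connected, because $\Lambda$ is a product of proper subsets of the two sides of $R$.

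Suppose that $T_0\setminus\Lambda$ is the disjoint union of open sets $A$ and $B$, with $R\setminus\Lambda\subset A$. Then $T_0$ is the disjoint union of the open sets $A\cup R$ and $B$. So $B$ is empty, as required.

\emph{Step 3: conclusion.} The function of Step~1 has a constant value $\ee$; take $\ee=1$ if $T\setminus D$ is empty. Since $K_1$ is not cornered, we can choose $J$ so that $\Gamma_J\subset W$ and $F(K_1,u)\subset\gamma$ for all $u\in J$. There is then an open set $O$, with $\Gamma_J\subset O\subset W$, such that $(y,y')\in T$ for each $x\in O\cap\inte M$.

Fix such an $x$. If $(\alpha_K,\beta_K)(x)=(0,0)$, then \eqref{factor} holds with any factor. Otherwise $(y,y')\notin D$. This is clear if $Z(y,y')$ is a point. In the other case it follows from (b), since by \eqref{slopes} the two arcs are not both segments. Hence $\ee(x)=\ee$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_local}]
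Take $J$ and $O$ from Lemma~\ref{lem_signs}. Exchanging $L_1$ and $L_2$ if necessary, we may assume
\begin{equation}\label{same_signs}
\alpha_K=\alpha_L\quad\text{and}\quad\beta_K=\beta_L\qquad\text{in }O\cap\inte M.
\end{equation}
From now on \eqref{not_cornered} is not needed. We prove that $\sigma_1=0$ on $J$.

Let $u\in J$ be an atom of $S_M$. The midpoint of $F(M,u)$ lies in $\Gamma_J$. By Assertion~\eqref{V} of Lemma~\ref{lem_chords}, the pairs
\[
\big(S_{K_1}(\{u\}),S_{K_2}(\{u\})\big)\quad\text{and}\quad\big(S_{L_1}(\{u\}),S_{L_2}(\{u\})\big)
\]
have the same minimum. They also have the same sum, and by \eqref{same_signs} their entries are in the same order. So $\sigma_1$ has no atoms in $J$. Since $\supp\sigma_1\subset\supp S_M$, it remains to prove that $\sigma_1$ vanishes near all but countably many points of $J\cap\supp S_M$.

Let $u\in J\cap\supp S_M$ be neither an atom of $S_M$ nor an endpoint of a nondegenerate arc $N(K_i,y)$. The faces $F(K_i,u)$ and $F(L_i,u)$ are points, say $k_i$ and $l_i$. For some $i$ we have $u\in\supp S_{K_i}$, and then $N(K_i,k_i)=\{u\}$. Exchanging the indices in both pairs preserves \eqref{same_signs} and replaces $\sigma_1$ by $-\sigma_1$. So we may assume $N(K_1,k_1)=\{u\}$. Then $k_1+k_2=l_1+l_2\in\Gamma_J$.

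Choose $t>0$ so small that the arc
\[
A=\{z\in\pa K_2:\scal{z}{u}\geq h_{K_2}(u)-t\}
\]
satisfies $k_1+A\subset O$. For $z\in A\setminus\{k_2\}$, the point $x=k_1+z$ lies in $\inte M$, by \eqref{common_normal}. Write its representations for the two pairs as
\[
(k_1,z),\quad(y^*,\tau(z))\qquad\text{and}\qquad(\psi(z),v),\quad(w^*,v^*),
\]
where $(\psi(z),v)$ has the same sign as $(k_1,z)$. Put also $\tau(k_2)=k_2$ and $\psi(k_2)=l_1$. The map $\tau$ is continuous on $A\setminus\{k_2\}$. The map $\psi$ is continuous at $k_2$, since $L_1\cap(x-L_2)$ tends to $\{l_1\}$ as $z\to k_2$.

Since $y^*\neq k_1$, we have $\scal{y^*}{u}<\scal{k_1}{u}$. Therefore
\begin{equation}\label{lyapunov}
\scal{\tau(z)}{u}>\scal{z}{u}\qquad\text{for }z\in A\setminus\{k_2\}.
\end{equation}
In particular $\tau(A)\subset A$. The iterates $\tau^j(z)$ converge to $k_2$, because at any other limit point the two sides of \eqref{lyapunov} would be equal.

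We claim that $\psi(\tau(z))=\psi(z)$. The pairs
\[
(k_1,\tau(z))\qquad\text{and}\qquad(\psi(z),v^*)
\]
represent the same point. If $\sg(k_1,z)=-1$, this point is $x-d$ and their signs are $\alpha_K(x)$ and $\alpha_L(x)$. If $\sg(k_1,z)=1$, it is $x+d$ and their signs are $\beta_K(x)$ and $\beta_L(x)$. In both cases the signs agree, by \eqref{same_signs}. If $\tau(z)\neq k_2$, the claim now follows from the definition of $\psi$. If $\tau(z)=k_2$, then $\psi(z)+v^*=l_1+l_2$, which forces $\psi(z)=l_1$.

Iterating the claim gives $\psi(z)=l_1$ for each $z\in A$. Hence $v=z+l_2-k_2$ belongs to $\pa L_2$ for each $z\in A$. A neighbourhood of $k_2$ in $\pa K_2$ is thus a translate of a neighbourhood of $l_2$ in $\pa L_2$. These neighbourhoods contain the faces of the two bodies in all directions close to $u$. So $h_{L_2}-h_{K_2}$ is linear near $u$, and $\sigma_1$ vanishes near $u$.
\end{proof}

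\section{Cross covariogram Problem for planar convex bodies}

We now pass from local to global agreement.

\begin{lemma}\label{lem_segment}
Let $P$ and $P'$ be distinct planar convex bodies with $h_P=h_{P'}$ on an open arc $J$. Then the support function of $\Delta=\conv\supp(1_P-1_{P'})$ agrees on $J$ with that of a segment or of a point.
\end{lemma}

\begin{proof}
We have $F(P,u)=F(P',u)$ for $u\in J$, and the union of these faces is connected. Let $\gamma$ be the component of $\pa P\cap\pa P'$ which contains it. Since $P\neq P'$, the set $\gamma$ is a closed arc with endpoints $a$ and $b$, possibly reduced to a point. By the maximality of $\gamma$, the two bodies do not coincide in any neighbourhood of $a$ or of $b$. Hence $a,b\in\Delta$.

Let $u\in J$ and $G=\{y:\scal{y}{u}>\max\{\scal{a}{u},\scal{b}{u}\}\}$. If $G\cap\pa P$ is not empty, it is an arc which meets $\gamma$ and contains neither $a$ nor $b$. So it is contained in $\gamma$. The same holds for $P'$, and therefore $G\cap\pa P=G\cap\pa P'$. Taking convex hulls gives $G\cap P=G\cap P'$. Thus $h_\Delta(u)=\max\{\scal{a}{u},\scal{b}{u}\}$.
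\end{proof}

\begin{lemma}\label{lem_global}
Assume \eqref{equation}, with $K_1$ a translate of neither $L_1$ nor $L_2$. Let $J$ be an open arc of $S^1$.
\begin{enumerate}[(I)]
\item\label{gI} If one of $\sigma_1$ and $\sigma_2$ vanishes on $J$, then the support of the other meets $J$ in at most four points.
\item\label{gII} If both vanish on $J$, then $\supp S_M$ meets $J$ in at most four points.
\end{enumerate}
\end{lemma}

\begin{proof}
We may translate three of the bodies at will, and then translate the fourth so as to preserve \eqref{equation}.

\emph{Assertion \eqref{gI}.} Suppose that $\sigma_1=0$ on $J$. After translations, $h_{K_1}=h_{L_1}$ and $h_{K_2}=h_{L_2}$ on $J$. We have $K_1\neq L_1$, and hence $K_2\neq L_2$. By \eqref{equation},
\[
(1_{K_1}-1_{L_1})\ast1_{K_2}=1_{L_1}\ast(1_{L_2}-1_{K_2}).
\]
By \eqref{titchmarsh} and Lemma~\ref{lem_segment} there are segments $I_1$ and $I_2$, possibly degenerate, with $h_{I_1}+h_{K_2}=h_{L_1}+h_{I_2}$ on $J$. Thus $\sigma_2=S_{I_1}-S_{I_2}$ on $J$.

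\emph{Assertion \eqref{gII}.} After translations, the four support functions agree on $J$. By \eqref{equation},
\[
(1_{K_1}-1_{L_1})\ast(1_{K_1}-1_{L_2})=1_{K_1}\ast(1_{K_1}+1_{K_2}-1_{L_1}-1_{L_2}).
\]
The left-hand side is not zero. By \eqref{titchmarsh} and Lemma~\ref{lem_segment}, $h_{I_1}+h_{I_2}=h_{K_1}+h_C$ on $J$, for two possibly degenerate segments $I_1$, $I_2$ and a nonempty compact convex set $C$. Since $S_C\geq0$, we get $S_M=2S_{K_1}\leq2(S_{I_1}+S_{I_2})$ on $J$.
\end{proof}

\begin{theorem}[Bianchi {\cite[Theorem~1.1]{B09}}]\label{teo_polygons}
If $H$, $K$, $H'$ and $K'$ are convex polygons with $g_{H,K}=g_{H',K'}$, then one of the two alternatives of Theorem~\ref{teo_cross} holds.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{teo_cross}]
In each of \eqref{ex1} and \eqref{ex2}, both cross covariograms are multiples of the same translate of the convolution of the uniform measures on the four segments. The multiples agree because $\la_2(H)\la_2(K)=\la_2(H')\la_2(K')$. This proves that the conditions are sufficient.

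Conversely, suppose that $g_{H,K}=g_{H',K'}$ and that the pairs are not trivial associates. Put $K_1=H$, $K_2=-K$, $L_1=H'$ and $L_2=-K'$. Then \eqref{equation} holds. Since $K_1+K_2=L_1+L_2$, the body $K_1$ is a translate of neither $L_1$ nor $L_2$.

By reflection in a line, Proposition~\ref{prop_local} also holds for arcs which end at $u_0$. Assertion~\eqref{gI} of Lemma~\ref{lem_global} then shows that $\Sigma=\supp\sigma_1\cup\supp\sigma_2$ has no accumulation point. So $\Sigma$ is finite, and it is not empty.

Applying Assertion~\eqref{gII} to the finitely many arcs of $S^1\setminus\Sigma$, we find that $\supp S_M$ is finite. Hence all four bodies are polygons, and Theorem~\ref{teo_polygons} completes the proof.
\end{proof}

\section{Convexity Problem in the plane}

By \eqref{galerne}, both sides of the following inequality are determined by $g_E$. It is therefore a test for convexity in terms of the covariogram alone.

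\begin{proposition}\label{prop_inequality}
Let $E\subset\R^2$ have finite perimeter and finite positive area. Then
\begin{equation}\label{inequality}
\la_2\big(\{x:\nabla g_E(x)\neq0\}\big)\leq\la_2(\Pi E).
\end{equation}
Equality holds if and only if $E$ is, up to a null set, a convex body.
\end{proposition}

\begin{proof}
We use the decomposition of the boundary of a planar set of finite perimeter; see \cite[Corollary~1]{ACMM} or \cite[4.2.25]{Fe}. There are at most countably many rectifiable Jordan curves $\Gamma_j$, bounding open sets $U_j$, and signs $\ee_j$, such that $1_E=\sum_j\ee_j1_{U_j}$ almost everywhere and the perimeter of $E$ is $\sum_j\cH^1(\Gamma_j)$. In particular $S_E$ and $\sum_jS_{U_j}$ have the same even part.

The isoperimetric inequality gives $\sum_j\la_2(U_j)<\infty$. Moreover $\|\nabla g_{U_j,U_k}\|_1\leq\cH^1(\Gamma_j)\la_2(U_k)$. Therefore
\[
\nabla g_E=\sum_{j,k}\ee_j\ee_k\nabla g_{U_j,U_k}\qquad\text{in }L^1(\R^2).
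\]
If $x\notin\Gamma_j-\Gamma_k$, the curves $\Gamma_j$ and $\Gamma_k+x$ do not meet, and $U_j$ and $U_k+x$ are nested or disjoint. So, outside the compact set $\Gamma_j-\Gamma_k$, the continuous function $g_{U_j,U_k}$ takes at most three values and is locally constant. Hence, up to a null set,
\begin{equation}\label{cover}
\{\nabla g_E\neq0\}\subset\bigcup_{j,k}(\Gamma_j-\Gamma_k).
\end{equation}

Let $\gamma_j$ parametrize $\Gamma_j$ by arc length, and consider the Lipschitz map $\Phi(s,t)=\gamma_j(s)-\gamma_k(t)$, defined on a torus. For each test function $\phi$ on $\R^2$ we have $\int(\phi\circ\Phi)\det D\Phi=0$. For smooth maps this is Stokes' theorem, since $\phi\,dx_1\wedge dx_2$ is exact. The Lipschitz case follows by mollification.

By the area formula, for almost every $x$ the set $\Phi^{-1}(x)$ is finite, $\det D\Phi$ exists and is not zero at each of its points, and the signs of these determinants add up to zero. Thus almost every point of $\Gamma_j-\Gamma_k$ has at least two preimages. A second use of the area formula gives
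\[
2\la_2(\Gamma_j-\Gamma_k)\leq\int|\det D\Phi|=\int_{S^1}\int_{S^1}|\det(u,v)|\,dS_{U_j}(u)\,dS_{U_k}(v).
\]
(The count of preimages is the translative form of Poincar\'e's formula.) Summing, and using \eqref{cover} and \eqref{zonoid}, we obtain
\begin{equation}\label{chain}
\la_2(\{\nabla g_E\neq0\})\leq\la_2\Big(\bigcup_{j,k}(\Gamma_j-\Gamma_k)\Big)\leq\sum_{j,k}\la_2(\Gamma_j-\Gamma_k)\leq\la_2(\Pi E).
\end{equation}

Suppose that equality holds. Then the sets $\Gamma_j-\Gamma_k$ overlap in null sets. For small $x$ the sets $U_j$ and $U_j+x$ meet. They have the same area, so their boundaries meet too. Thus each $\Gamma_j-\Gamma_j$ is a neighbourhood of $o$. It follows that there is only one curve $\Gamma$, and that $E$ is equivalent to the domain $U$ which it bounds.

We finish with a comparison of widths, as in \cite{BBD}. Let $C=\conv\Gamma$. The number $2h_{\Pi E}(v)$ is the integral, over the lines parallel to $v$, of the number of their points on $\Gamma$. Every line through $\inte C$ meets $\Gamma$ at least twice, so $\Pi C\subset\Pi E$. On the other hand,
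\[
\la_2(\Pi E)=\la_2(\Gamma-\Gamma)\leq\la_2(DC)=\la_2(\Pi C).
\]
Hence $\Pi E=\Pi C$, and almost every line meets $\Gamma$ at most twice. If $U$ were not convex, some segment with endpoints in $U$ would leave the closure of $U$. All lines near that segment would meet $\Gamma$ at least four times. So $U$ is convex.

Conversely, let $K$ be a convex body. The function $g_K^{1/2}$ is concave on $DK$ and attains its maximum only at $o$. So $\nabla g_K\neq0$ almost everywhere in $DK$, and both sides of \eqref{inequality} equal $\la_2(DK)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo_measurable}]
The set $E$ has area $g_K(o)$ and finite perimeter, and $\Pi E=\Pi K$. Equality holds in \eqref{inequality} for $K$, and therefore for $E$. So $E$ is equivalent to a convex body. The conclusion follows from \cite{AB09}, or from Theorem~\ref{teo_cross} and the fact that a parallelogram $K$ is a translate of $\frac12DK$.
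\end{proof}

\section{Convexity Problem for $C^2_+$ bodies in $\R^3$}

In $\R^3$ the count of crossings is replaced by a classical identity, which reduces to Blaschke's relation for bodies of constant width. Let $L\subset\R^3$ be a convex body and let $V$ denote mixed volume. We have $\la_3(DL)=2\la_3(L)+6V(L,L,-L)$ and $\int w_L\,dS_L=3\la_3(L)+3V(L,L,-L)$. Hence
\begin{equation}\label{blaschke}
4\la_3(L)=2\int_{S^2}w_L\,dS_L-\la_3(DL).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{teo_space}]
Replace $E$ by the set of its points of density one. Then $E-E=\{g_E>0\}=\inte DK$. So the closed convex hull $C$ of $E$ is a convex body with $DC=DK$, and $w_C=w_K$. We may assume $B(o,r_0)\subset C$ for some $r_0>0$. We shall prove that
\begin{equation}\label{trace}
\cH^2(\pa C\setminus\pa^*E)=0.
\end{equation}
The positive constants $c_i$ below depend only on $K$ and $C$.

By Blaschke's rolling theorem \cite[Section~3.2]{Sc}, some ball is a summand of $K$, and $K$ is a summand of some ball. Since $C$ is a summand of $DK$, it is a summand of a ball, of radius $\rho$ say. If $q\in\pa C$ has outer normal $u$, then $C\subset B(q-\rho u,\rho)$. Therefore the cap
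\[
C(u,t)=\{y\in C:\scal{y}{u}\geq h_C(u)-t\}
\]
is contained in $B(q,\sqrt{2\rho t})$.

Let $k_\pm$ be the point of $\pa K$ with outer normal $\pm u$, and let $x=k_+-k_--tu$. Then $E\cap(E+x)\subset C(u,t)$, because $\scal{x}{u}=w_C(u)-t$. The set $K\cap(K+x)$ contains the intersection of two balls of fixed radius which overlap to depth $t$. Hence, for small $t$ and all $u$,
\begin{equation}\label{thick}
\la_3\big(E\cap C(u,t)\big)\geq g_E(x)=g_K(x)\geq c_1t^2.
\end{equation}

Fix $p\in\pa C$ and a small $r<r_0/8$. Let $t<r_0/4$ be much smaller than $r^2$. Since $\pa C$ is a compact Lipschitz surface, $\pa C\cap B(p,r)$ contains at least $c_2r^2/t$ points whose mutual distances exceed $2\sqrt{2\rho t}$. The caps of depth $t$ at these points are disjoint and lie in $B(p,2r)$.

If $y$ belongs to one of these caps, say $C(u,t)$, then $\scal{p}{u}\geq h_C(u)-t-2r\geq r_0/2$. So $y+v\notin C$, where $v=3tp/r_0$. By \eqref{thick} and the usual estimate for translates of a function of bounded variation,
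\[
c_1c_2r^2t\leq\int_{B(p,2r)}|1_E(y+v)-1_E(y)|\,dy\leq|v|\,\cH^2\big(\pa^*E\cap B(p,3r)\big).
\]
Thus $\cH^2(\pa^*E\cap B(p,3r))\geq c_3r^2$ for each $p\in\pa C$ and each small $r$. A Borel set of finite $\cH^2$ measure has two-dimensional density zero at $\cH^2$-almost every point outside it \cite[Section~2.8]{AFP}. This proves \eqref{trace}.

The rectifiable sets $\pa C$ and $\pa^*E$ have the same tangent plane at almost every common point. Since $w_K$ is even and positive, \eqref{trace} gives
\[
\int_{S^2}w_C\,dS_C\leq\int_{S^2}w_K\,dS_E=\int_{S^2}w_K\,dS_K.
\]
By \eqref{blaschke}, $\la_3(C)\leq\la_3(K)=\la_3(E)$. Since $E\subset C$, the two sets differ by a null set.
\end{proof}

\begin{remark}
The proof of \eqref{trace} works in every dimension. The restriction to $\R^3$ comes from \eqref{blaschke}, for which we know no substitute when $n\geq4$.
\end{remark}

\end{document}
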